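\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb,enumerate,hyperref,cleveref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\DeclareMathOperator{\Inf}{Inf}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\E}{\mathbb{E}}

\title{Quasipolynomial influence for bounded low degree functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Every degree~$d$ function $f\colon\{\pm1\}^n\to[-1,1]$ has a variable of influence at least $(\Var[f]/2d)^{O(\log^2 2d)}$. This is the Aaronson--Ambainis conjecture up to a quasipolynomial loss. It follows that bounded low degree functions on the cube and on the middle slice are close to decision trees of quasipolynomial depth, and that every quantum query algorithm can be simulated classically, on most inputs, with quasipolynomial overhead.
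\end{abstract}

\section{Introduction} \label{sec:introduction}

Nisan and Szegedy~\cite{NS} proved that a degree~$d$ polynomial which takes only two values on the Boolean cube depends on at most $d2^{d-1}$ variables. The bound was later reduced to $O(2^d)$~\cite{CHS,Wellens}, and the theorem was carried over to the slice~\cite{FI}. Filmus~\cite{Filmus} determined exactly on which slices such a junta theorem holds, for functions with values in any finite set~$A$. All of these results need $A$ to be finite. Our subject is the case $A=[-1,1]$, for which we use the following terms:
\begin{itemize}
\item A function $f\colon\{\pm1\}^n\to\mathbb{R}$ is \emph{bounded} if $|f(x)|\le1$ for all $x$. It has \emph{degree~$d$} if it agrees with a polynomial of degree at most~$d$.
\item The \emph{influence} of the $i$th variable is $\Inf_i[f]=\frac14\E[(f(x)-f(x^i))^2]$, where $x$ is uniformly random and $x^i$ is $x$ with the $i$th coordinate negated.
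\item Two functions $f,g$ are \emph{$\epsilon$-close} if $\E[(f-g)^2]\le\epsilon$.
\end{itemize}

The example $(x_1+\dots+x_n)/n$ shows that a bounded low degree function need not be a junta. Dinur, Friedgut, Kindler and O'Donnell~\cite{DFKO} showed that it is always close to a junta on $2^{O(d)}$ variables, and that some variable has influence at least $\Var[f]^{O(1)}2^{-O(d)}$. The junta size has to be exponential, even for Boolean functions. For Boolean functions, however, the exponential disappears when juntas are replaced by decision trees: a Boolean degree~$d$ function has a decision tree of depth $d^{O(1)}$~\cite{NS}, and a variable of influence at least $\Var[f]/d^{O(1)}$~\cite{OSSS}.

Aaronson and Ambainis~\cite{AA} conjectured that every bounded degree~$d$ function has a variable of influence at least $(\Var[f]/2d)^{O(1)}$. The conjecture is known for special classes of functions, including multilinear forms whose coefficients have equal magnitude~\cite{Montanaro} and certain completely bounded polynomials~\cite{BSW,Escudero}. It is also known for suitable random restrictions~\cite{Bhattacharya}. For general functions, the best earlier bound that we are aware of is $\Var[f]^2 2^{-O(d)}$~\cite{DFKO,OZ}. We do not prove the conjecture itself, but we reduce the loss from exponential to quasipolynomial.

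\begin{theorem} \label{thm:main}
There is an absolute constant $c$ such that for all $d\ge1$, every bounded degree~$d$ function $f$ on $\{\pm1\}^n$ satisfies
\[
 \max_i \Inf_i[f] \ge \left(\frac{\Var[f]}{2d}\right)^{c\log^2(2d)}.
\]
\end{theorem}

As in~\cite{AA}, an influential variable leads to a structure theorem.

\begin{theorem} \label{thm:tree}
For every $\epsilon\in(0,1)$, every bounded degree~$d$ function on $\{\pm1\}^n$ is $\epsilon$-close to a decision tree, with real values at the leaves, of depth $(2d/\epsilon)^{O(\log^2 2d)}$.
\end{theorem}

\paragraph{Quantum algorithms} The conjecture was motivated by the question of whether large quantum speedups require structured inputs. \Cref{thm:tree} shows that on uniformly random inputs, the speedup in estimating an acceptance probability is at most quasipolynomial.

\begin{corollary} \label{cor:quantum}
Suppose that a quantum algorithm makes $Q\ge1$ queries to an input in $\{0,1\}^n$, and let $\epsilon,\delta\in(0,1)$. There is a deterministic classical algorithm making $(2Q/\epsilon\delta)^{O(\log^2 2Q)}$ queries which estimates the acceptance probability to within $\epsilon$ on all but a $\delta$ fraction of the inputs.
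\end{corollary}

\paragraph{The slice} For even $n$, the \emph{middle slice} is the set of $x\in\{\pm1\}^n$ with $\sum_i x_i=0$. Boundedness, degree and closeness are defined on it as above, using its uniform measure.

\begin{theorem} \label{thm:slice}
For every $\epsilon\in(0,1)$, every bounded degree~$d$ function on the middle slice is $\epsilon$-close to a decision tree of depth $2^{O(\log^3(2d/\epsilon))}$.
\end{theorem}

\paragraph{The method} After a random half of the variables is fixed $\log d$ times, a degree~$d$ function is essentially linear, and for linear functions the conjecture is easy. The difficulty is that a single round could raise an influence from $\tau$ to a smaller power of $\tau$, as happens for the tribes function. We show that for a bounded low degree function, a round typically raises influences only from $\tau$ to $\tau^{1-o(1)}$. Roughly speaking, if fixing half of the variables makes the $j$th variable influential, then fixing a small set of variables does so too. When all influences are small, many of these small sets are disjoint, and this contradicts the bound on block sensitivity.

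Several ingredients come from earlier work. The reduction to the linear part by random restriction is from~\cite{DFKO}. Block sensitivity of bounded polynomials was studied in~\cite{BB,FHKL}, and Lovett and Zhang~\cite{LZ} proposed it as a route to the conjecture. Passing from a maximal disjoint family to a hitting set goes back to Nisan and Smolensky (see~\cite{BW}). Using noise to suppress rare derivatives is the idea of Kahn, Kalai and Linial~\cite{KKL}. Our clustering step is in the spirit of the kernel arguments for spread families~\cite{ALWZ}. The plan of reducing the degree recursively was suggested by proofs of Bohnenblust--Hille inequalities~\cite{BPS,DMP}.

\paragraph{Structure of the paper} \Cref{sec:prel} collects the tools that we use. All of the results above are proved in \Cref{sec:main}, and \Cref{sec:remarks} discusses what is left open.

\section{Preliminaries} \label{sec:prel}

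Constants hidden by $O(\cdot)$ are absolute, and $\log$ is to base~$2$. See~\cite{ODonnell} for the standard facts below.

\paragraph{Fourier expansion} We identify a function on $\{\pm1\}^n$ with its multilinear expansion $f(x)=\sum_S\hat f(S)x_S$, where $x_S=\prod_{i\in S}x_i$. For $y\in[-1,1]^n$ we have $f(y)=\E_{x\sim\mu_y}[f(x)]$, where $\mu_y$ is the product measure with mean $y$. In particular, $|f(y)|\le\|f\|_\infty$. We write $x^B$ for the result of negating the coordinates in $B$.

\paragraph{Derivatives} For $J\subseteq[n]$ let
\[
 \partial_Jf=\sum_{S\supseteq J}\hat f(S)x_{S\setminus J},
\]
and write $\partial_i$ for $\partial_{\{i\}}$. The value $\partial_Jf(x)$ is a signed average of the values $f(x^I)$ for $I\subseteq J$. Thus $\partial_if(x)=x_i(f(x)-f(x^i))/2$ and $\Inf_i[f]=\|\partial_if\|_2^2$. If $f$ has degree~$d$ then $\sum_i\Inf_i[f]\le d\|f\|_2^2$.

\paragraph{Restrictions and noise} A \emph{half restriction} of $f$ is obtained by choosing a uniformly random set $Z\subseteq[n]$ and fixing the variables in $Z$ to uniformly random values. If $g$ is a half restriction of $f$, then given $Z$,
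\begin{equation} \label{eq:restriction}
 \E[\hat g(I)^2]=\sum_{S\colon S\setminus Z=I}\hat f(S)^2 .
\end{equation}
Throughout, $\rho=1/\sqrt2$ and $Tf(x)=f(\rho x)$. Taking $I=\emptyset$ in~\eqref{eq:restriction} and averaging over $Z$ gives
\begin{equation} \label{eq:noise}
 \E_{Z,x}\bigl[\E[f\mid x|_Z]^2\bigr]=\sum_S2^{-|S|}\hat f(S)^2=\|Tf\|_2^2 .
\end{equation}
The hypercontractive inequality gives $\|Tf\|_2\le\|f\|_{3/2}$ and $\|Tf\|_3\le\|f\|_2$.

\paragraph{Block sensitivity} Markov's inequality for polynomials states that a univariate degree~$d$ polynomial $P$ satisfies $\max_{[-1,1]}|P'|\le d^2\max_{[-1,1]}|P|$. It has the following well-known consequence~\cite{NS,FHKL}.

\begin{lemma} \label{lem:bs}
Let $f$ be a bounded degree~$d$ function and let $x\in\{\pm1\}^n$. Then $\sum_i|\partial_if(x)|\le2d^2$. Moreover, if $B_1,\dots,B_N$ are disjoint then $\sum_a|f(x)-f(x^{B_a})|\le4d^2$.
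\end{lemma}
\begin{proof}
For a set $B$, let $P(t)$ be the value of $f$ at the point obtained from $x$ by multiplying the coordinates in $B$ by $t$. Then $|\sum_{i\in B}x_i\partial_if(x)|=|P'(1)|\le d^2$. Taking $B$ to index first the positive and then the negative terms $x_i\partial_if(x)$ proves the first claim. For the second, apply the first at the point $(1,\dots,1)$ to the function on $\{\pm1\}^N$ which multiplies block $B_a$ of $x$ by its $a$th input and then evaluates $f$.
\end{proof}

\paragraph{The Bohnenblust--Hille inequality} We need only the following weak form of the main result of Defant, Masty{\l}o and P\'erez.

\begin{theorem}[\cite{DMP}] \label{thm:BH}
There is a constant $C_0\ge1$ such that for all $m\ge1$, every degree~$m$ function $g$ on $\{\pm1\}^n$ satisfies $(\sum_J|\hat g(J)|^q)^{1/q}\le C_0^m\|g\|_\infty$, where $q=\frac{2m}{m+1}$.
\end{theorem}

\begin{corollary} \label{cor:BH}
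If $g$ has degree $\Delta\ge1$ and $q=\frac{2m}{m+1}$, then $(\sum_{|J|\le m}|\hat g(J)|^q)^{1/q}\le e(C_0\Delta^2)^m\|g\|_\infty$.
\end{corollary}
\begin{proof}
The homogeneous degree~$r$ part of $g$, evaluated at $x$, is the coefficient of $t^r$ in $g(tx)$. By $r$ applications of Markov's inequality, its magnitude is at most $\Delta^{2r}\|g\|_\infty/r!$. Sum over $r\le m$ and apply \Cref{thm:BH} to the part of $g$ of degree at most~$m$.
\end{proof}

\section{Main theorems} \label{sec:main}

Everything follows from one statement about a single half restriction.

\begin{theorem} \label{thm:halving}
There is an integer $C\ge1$ such that the following holds for all integers $K\ge C$ and $1\le m\le\sqrt K$.

Let $f$ be a bounded degree~$K$ function all of whose influences are at most $K^{-m^2}$, and let $g$ be a half restriction of $f$. Let $U=\{j:\Inf_j[g]>K^{-m^2+Cm}\}$. Then
\[
 \E\Bigl[\sum_{j\in U}\Inf_j[g]\Bigr]\le K^{-2}.
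\]
\end{theorem}

We first derive the results on the cube from it.

\begin{proof}[Proof of \Cref{thm:main}]
Let $v=\Var[f]\le1$. We may assume that $v>0$. Put $R=\lceil\log d\rceil$, and $m_t=C(R-t)+3$ for $0\le t\le R$. Let $K=\lceil C'd/v\rceil$, where the constant $C'\ge\max(C,4)$ is large enough to ensure $m_0\le\sqrt K$. We will show that some influence of $f$ exceeds $K^{-m_0^2}$. This suffices, since $K\le(2d/v)^{O(1)}$ and $m_0=O(\log2d)$.

Suppose otherwise. We construct random bounded degree~$d$ functions $f=f_0,f_1,\dots,f_R$ such that all influences of $f_t$ are at most $K^{-m_t^2}$. Given $f_t$, let $g$ be a half restriction of $f_t$, and let $U$ be as in \Cref{thm:halving} with $m=m_t$. Let $f_{t+1}$ be the average of $g$ over the variables in $U$. Averaging deletes the monomials which meet $U$, so it preserves the degree bound and increases no influence. It also preserves boundedness. Since $m_{t+1}^2=(m_t-C)^2\le m_t^2-Cm_t$, the function $f_{t+1}$ is as required.

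Let $\omega_t(k)$ be the probability that a binomial variable with parameters $k$ and $2^{t-R}$ equals~$1$, and define
\[
 V_t(h)=\sum_S\omega_t(|S|)\,\hat h(S)^2 .
\]
By~\eqref{eq:restriction}, given $f_t$ we have $\E[V_{t+1}(g)]=V_t(f_t)$. The monomials deleted from $g$ have total weight at most $\sum_{j\in U}\Inf_j[g]$. Hence \Cref{thm:halving} gives
\[
 \E[V_R(f_R)]\ge V_0(f)-RK^{-2}.
\]
As $1/2d<2^{-R}\le1/d$, we have $\omega_0(k)\ge1/(2ed)$ for $1\le k\le d$, and so $V_0(f)\ge v/(2ed)$. On the other hand, $m_R=3$, so \Cref{lem:bs} gives
\[
 V_R(f_R)=\sum_i\hat f_R(\{i\})^2\le K^{-9/2}\sum_i\E[|\partial_if_R|]\le2d^2K^{-9/2}\le K^{-2},
\]
where the expectation is over the input. Since $R+1\le d$, we get $v\le2ed^2/K^2\le(2e/16)v^2<v$, a contradiction.
\end{proof}

\begin{proof}[Proof of \Cref{thm:tree} and \Cref{cor:quantum}]
Let $\tau=(\epsilon/4d)^{c\log^2(2d)}$. As long as the current restriction of $f$ has variance more than $\epsilon/2$, query its most influential variable. That variable has influence at least $\tau$, so the query reduces the sum of the influences by at least $\tau$ in expectation. The sum starts at no more than $d$, so the expected number of queries is at most $d/\tau$.

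Truncate the tree at depth $\lceil2d/(\tau\epsilon)\rceil$, and label each leaf with the mean of $f$ on it. The truncation affects at most an $\epsilon/2$ fraction of the inputs, and all variances are at most~$1$. The squared error is therefore at most $\epsilon$.

The acceptance probability of a $Q$-query quantum algorithm is a bounded function of degree $2Q$~\cite{BBCMW}. The corollary follows from the theorem with error $\epsilon^2\delta$.
\end{proof}

We prove \Cref{thm:halving} in \Cref{sec:amplification,sec:derivatives,sec:clustering,sec:heavy,sec:light}, and \Cref{thm:slice} in \Cref{sec:slice}. Until then, $f,K,m$ are as in \Cref{thm:halving}, $K$ exceeds a sufficiently large absolute constant, and
\[
 \tau=K^{-m^2}.
\]

\subsection{Amplification} \label{sec:amplification}

We replace each derivative $\partial_jf$ by a polynomial which behaves like the indicator of the event that $|\partial_jf|$ is not too small. Define
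\[
 \phi(s)=\bigl(1-(1-s^2)^{K^{11}}\bigr)^{K^2}.
\]

\begin{lemma} \label{lem:amplifier}
For all $s\in[-1,1]$:
\begin{enumerate}[(a)]
\item $0\le\phi(s)\le\min(1,K^{11}s^2)$.
\item If $|s|\ge K^{-5}$ then $\phi(s)\ge1/2$.
\item If $|s|\le K^{-6}$ then $\phi(s)\le K^{-K^2}$.
\item $|\phi'(s)|\le2K^{13}$ and $|\phi'(s)|\le6K^{13}(\phi(s)+\tau^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\phi=h^{K^2}$, where $h(s)=1-(1-s^2)^{K^{11}}$. We have $0\le h(s)\le\min(1,K^{11}s^2)$, which gives (a) and~(c). If $|s|\ge K^{-5}$ then $h(s)\ge1-e^{-K}$, so $\phi(s)\ge1-K^2e^{-K}$, which gives~(b). Finally, $|h'|\le2K^{11}$, so $|\phi'|\le2K^{13}h^{K^2-1}$. This gives (d), since
\[
 h^{K^2-1}\le(\phi+\tau^2)^{1-1/K^2}\le\tau^{-2/K^2}(\phi+\tau^2)
 \quad\text{and}\quad
 \tau^{-2/K^2}\le K^{2/K}\le3. \qedhere
\]
\end{proof}

Let $F_j(x)=\phi(\partial_jf(x))$ for $x\in\{\pm1\}^n$. This is a $[0,1]$-valued function of degree $\Delta=2K^{14}$. Parts (a) and~(d) give, for all $j$ and $k$,
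\begin{equation} \label{eq:F}
 \|F_j\|_2^2\le\E[F_j]\le K^{11}\Inf_j[f],
 \qquad
 \sum_j\|\partial_kF_j\|_2^2\le4K^{26}\sum_j\|\partial_j\partial_kf\|_2^2\le4K^{27}\tau .
\end{equation}

The following estimate is the heart of the proof.

\begin{lemma} \label{lem:key}
We have $\sum_j\|TF_j\|_2^2\le K^{O(m)}\tau$.
\end{lemma}

\begin{proof}[Proof of \Cref{thm:halving}, given \Cref{lem:key}]
Let $Z$ be the set of fixed variables, and put
\[
 N_j=\E[F_j\mid x|_Z],\qquad s_j=K^{-5}\E\bigl[\,|\partial_jf|\bigm|x|_Z\bigr].
\]
\Cref{lem:bs} shows that $\sum_js_j\le2K^{-3}$. \Cref{lem:amplifier}(b) shows that $s^2\le2\phi(s)+K^{-5}|s|$ on $[-1,1]$, and so $\Inf_j[g]\le2N_j+s_j$ for $j\notin Z$.

Let $\delta=K^{Cm}\tau$ and $j\in U$. Either $\Inf_j[g]\le2s_j$, or $\Inf_j[g]\le4N_j$. In the latter case $\Inf_j[g]\le\Inf_j[g]^2/\delta\le16N_j^2/\delta$. Using~\eqref{eq:noise} and \Cref{lem:key}, we obtain
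\[
 \E\Bigl[\sum_{j\in U}\Inf_j[g]\Bigr]\le4K^{-3}+\frac{16}{\delta}\sum_j\|TF_j\|_2^2\le4K^{-3}+K^{O(m)-Cm},
\]
which is at most $K^{-2}$ for a large enough constant $C$.
\end{proof}

\subsection{Relative bounds on derivatives} \label{sec:derivatives}

The function $TF_j$ is usually very small. We need a bound on its derivatives which is proportional to its value at the given point, rather than to its maximum. Let
\[
 q=\frac{2m}{m+1},\qquad W_j=TF_j+\tau^2 .
\]

\begin{lemma} \label{lem:relative}
There is $1\le\Lambda\le K^{O(m)}$, depending only on $K$ and $m$, such that for all $j$ and all $x\in\{\pm1\}^n$,
\[
 \sum_{|J|\le m}|\partial_JTF_j(x)|^q\le(\Lambda W_j(x))^q .
\]
\end{lemma}
\begin{proof}
Let $h=\partial_jf$ and $G=F_j+\tau^2$. By \Cref{lem:amplifier}(d), the function $\ln(\phi+\tau^2)$ is $6K^{13}$-Lipschitz. Since $|e^a-e^b|\le(e^a+e^b)|a-b|$, for every $z\in\{\pm1\}^n$ we have
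\[
 |\partial_kG(z)|\le6K^{13}\bigl(G(z)+G(z^k)\bigr)|\partial_kh(z)| .
\]
Let $y\in[-0.9,0.9]^n$. Then $\mu_y(z^k)\le19\mu_y(z)$, and $\partial_kh$ does not depend on the $k$th coordinate. Averaging over $z\sim\mu_y$ and applying \Cref{lem:bs} to the bounded function $h$, we get
\[
 \sum_k|\partial_kG(y)|\le120K^{13}\E_{z\sim\mu_y}\Bigl[G(z)\sum_k|\partial_kh(z)|\Bigr]\le LG(y),
 \qquad L=240K^{15}.
\]
In other words, $\ln G$ is $L$-Lipschitz on $[-0.9,0.9]^n$ with respect to the maximum norm.

Now fix $x$, and consider $g(w)=G(\rho x+w/L)$ for $w\in\{\pm1\}^n$. The point $\rho x+w/L$ lies in $[-0.9,0.9]^n$, so $\|g\|_\infty\le eG(\rho x)=eW_j(x)$. The function $g$ is multilinear of degree $\Delta$, and $\hat g(J)=L^{-|J|}\partial_JG(\rho x)$. Moreover, $|\partial_JTF_j(x)|\le|\partial_JG(\rho x)|$ for all $J$, including $J=\emptyset$. \Cref{cor:BH} now proves the lemma with $\Lambda=e^2(C_0L\Delta^2)^m$.
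\end{proof}

\subsection{Clustering of monomials} \label{sec:clustering}

We sort the monomials of $F_j$ into two kinds. Those of the first kind contain a few variables which very rarely occur together. Those of the second kind lie inside a small set determined by a few of their variables. The relevant parameters are
\[
 \lambda=(2\Lambda)^{-(m+1)},\qquad\kappa=\lambda^2\tau^6,\qquad\theta=\kappa^{1/m}.
\]
Note that $\kappa\ge K^{-O(m^2)}$ and $\theta\ge K^{-O(m)}$. Since $m^2\le K$ and $K$ is large, we also have
\begin{equation} \label{eq:tiny}
 K^{-2K^2}\le\kappa\tau .
\end{equation}

For $J\subseteq[n]$ let
\[
 P_j(J)=\|\partial_JF_j\|_2^2=\sum_{S\supseteq J}\hat F_j(S)^2 .
\]
A \emph{pair} is a tuple $(j,J)$ with $j\in[n]$ and $|J|\le m$. It is \emph{light} if $P_j(J)\le\kappa$, and \emph{heavy} otherwise. The \emph{cluster} of a heavy pair is
\[
 H_j(J)=\{k\in[n]:P_j(J\cup\{k\})\ge\theta P_j(J)\},
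\]
a set which contains $J$. Since $F_j$ has degree $\Delta$, we have $\sum_kP_j(J\cup\{k\})\le\Delta P_j(J)$, and so
\begin{equation} \label{eq:size}
 |H_j(J)|\le\Delta/\theta\le K^{O(m)}.
\end{equation}
A set of size at most $\Delta$ has at most $(\Delta+1)^m$ subsets of size at most $m$. Therefore, for all $j$ and $k$,
\begin{equation} \label{eq:count}
 \sum_{|J|\le m}P_j(J)\le(\Delta+1)^m\|F_j\|_2^2,
 \qquad
 \sum_{|J|\le m}P_j(J\cup\{k\})\le(\Delta+1)^m\|\partial_kF_j\|_2^2 .
\end{equation}
Together with~\eqref{eq:F}, this shows that
\begin{equation} \label{eq:total}
 \sum_{\text{pairs }(j,J)}P_j(J)\le K^{O(m)}.
\end{equation}

\begin{lemma} \label{lem:clustering}
For every $j$ and every $S\subseteq[n]$, either there is a light pair $(j,J)$ with $J\subseteq S$, or there is a heavy pair $(j,J)$ with $J\subseteq S\subseteq H_j(J)$.
\end{lemma}
\begin{proof}
Start with $J=\emptyset$, for which $P_j(J)\le1$. While $(j,J)$ is heavy and $S\not\subseteq H_j(J)$, add to $J$ an element of $S\setminus H_j(J)$. Each step multiplies $P_j(J)$ by a factor less than $\theta$. As $\theta^m=\kappa$, the process stops after at most $m$ steps.
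\end{proof}

\subsection{Heavy pairs} \label{sec:heavy}

If the monomials inside a cluster carry noticeable weight, then some assignment to the cluster makes the $j$th variable sensitive with noticeable probability. Block sensitivity limits the number of disjoint clusters of this kind, while the bound on the influences limits the weight of the clusters through any one variable.

\begin{lemma} \label{lem:heavy}
We have
\[
 \sum_{(j,J)\text{ heavy}}\;\sum_{J\subseteq S\subseteq H_j(J)}\hat F_j(S)^2\le K^{O(m)}\tau .
\]
\end{lemma}
\begin{proof}
Let $A_j=\{x:|\partial_jf(x)|\ge K^{-6}\}$. For a heavy pair $(j,J)$ with cluster $H$, define
\[
 \beta_j(J)=\max_{\alpha\in\{\pm1\}^H}\Pr\bigl[x\in A_j\bigm|x|_H=\alpha\bigr].
\]

We first bound the inner sum, which equals $\|\E[\partial_JF_j\mid x|_H]\|_2^2$. Let $A'$ consist of all $x$ such that $x^I\in A_j$ for some $I\subseteq J$. Since $J\subseteq H$, we have $\Pr[A'\mid x|_H]\le2^m\beta_j(J)$. Outside $A'$, \Cref{lem:amplifier}(c) shows that $|\partial_JF_j|\le K^{-K^2}$. By Cauchy--Schwarz,
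\[
 \bigl|\E[\partial_JF_j\mid x|_H]\bigr|\le\bigl(2^m\beta_j(J)\E[(\partial_JF_j)^2\mid x|_H]\bigr)^{1/2}+K^{-K^2}.
\]
Square and take expectations. By~\eqref{eq:tiny} and heaviness, $K^{-2K^2}\le\tau P_j(J)$, and so
\[
 \sum_{J\subseteq S\subseteq H}\hat F_j(S)^2\le\bigl(2^{m+1}\beta_j(J)+2\tau\bigr)P_j(J).
\]
In view of~\eqref{eq:total}, it remains to prove that
\begin{equation} \label{eq:goal}
 \sum_{(j,J)\text{ heavy}}\beta_j(J)P_j(J)\le K^{O(m)}\tau .
\end{equation}

\smallskip

The \emph{block} of a heavy pair is $H_j(J)\cup\{j\}$. Go over the heavy pairs in non-increasing order of $\beta_j(J)$, and select a pair whenever its block is disjoint from the blocks of all pairs selected before it. Let the selected pairs be $(j_a,J_a)$, with clusters $H_a$, blocks $B_a$, values $\beta_a$, and maximizing assignments $\alpha_a$. We claim that
\begin{equation} \label{eq:packing}
 \sum_a\beta_a\le4K^8 .
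\end{equation}
Choose $y\in\{\pm1\}^n$ uniformly at random, and let $y_{(a)}$ be the result of overwriting $y|_{H_a}$ with $\alpha_a$. Then $y_{(a)}\in A_{j_a}$ with probability $\beta_a$. When this happens, the values of $f$ at $y_{(a)}$ and at its neighbor in direction $j_a$ are at least $2K^{-6}$ apart, so one of them is at least $K^{-6}$ away from $f(y)$. Both points differ from $y$ only inside $B_a$. The blocks are disjoint, so by \Cref{lem:bs}, for every $y$ this happens for at most $4K^8$ indices $a$. Taking expectations gives~\eqref{eq:packing}.

Next, fix a coordinate $k$. If the block of $(j,J)$ contains $k$, then either $j=k$ or $P_j(J)\le P_j(J\cup\{k\})/\theta$. By \eqref{eq:count} and~\eqref{eq:F},
\begin{equation} \label{eq:load}
 \sum_{\substack{(j,J)\text{ heavy}\\k\in H_j(J)\cup\{j\}}}P_j(J)
 \le(\Delta+1)^m\Bigl(\|F_k\|_2^2+\frac1\theta\sum_j\|\partial_kF_j\|_2^2\Bigr)\le K^{O(m)}\tau .
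\end{equation}

The block of every heavy pair $(j,J)$ meets some $B_a$ with $\beta_a\ge\beta_j(J)$. Hence the left side of~\eqref{eq:goal} is at most $\sum_a\beta_a|B_a|$ times the bound in~\eqref{eq:load}. Now \eqref{eq:size} and~\eqref{eq:packing} give~\eqref{eq:goal}.
\end{proof}

\subsection{Light pairs} \label{sec:light}

The monomials which contain a light pair are handled by the noise. Small values of the corresponding derivatives are controlled by \Cref{lem:relative}, and large values by hypercontractivity.

\begin{lemma} \label{lem:light}
For every $j$,
\[
 \sum_{J\colon(j,J)\text{ light}}\|\partial_JTF_j\|_2^2\le\frac12\|TF_j\|_2^2+\frac12\tau^4+\tau\sum_{|J|\le m}P_j(J).
\]
\end{lemma}
\begin{proof}
Write $g_J=\partial_JTF_j=\rho^{|J|}T\partial_JF_j$. Consider separately the cases $|g_J|\le\lambda W_j$ and $|g_J|>\lambda W_j\ge\lambda\tau^2$. This gives the pointwise inequality
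\[
 g_J^2\le(\lambda W_j)^{2-q}|g_J|^q+\frac{|g_J|^3}{\lambda\tau^2}.
\]
Since $2-q=\frac{2}{m+1}$, we have $\lambda^{2-q}=1/(4\Lambda^2)$. By \Cref{lem:relative}, the first terms sum over all $|J|\le m$ to at most $W_j^2/4$, whose expectation is at most $\frac12\|TF_j\|_2^2+\frac12\tau^4$. For the second term, if $(j,J)$ is light then hypercontractivity gives
\[
 \E[|g_J|^3]\le\|\partial_JF_j\|_2^3\le\sqrt\kappa\,P_j(J)=\lambda\tau^3P_j(J). \qedhere
\]
\end{proof}

We can now complete the proof of \Cref{thm:halving}.

\begin{proof}[Proof of \Cref{lem:key}]
Let $\mathcal I=\{j:\Inf_j[f]\ge\tau^3\}$, so that $|\mathcal I|\le K/\tau^3$. If $j\notin\mathcal I$, then hypercontractivity and~\eqref{eq:F} give
\[
 \|TF_j\|_2^2\le\|F_j\|_{3/2}^2\le\E[F_j]^{4/3}\le K^{15}\tau\Inf_j[f].
\]
These indices contribute at most $K^{16}\tau$ in total.

For $j\in\mathcal I$ we use \Cref{lem:clustering}. Since $\|\partial_JTF_j\|_2^2=\sum_{S\supseteq J}2^{-|S|}\hat F_j(S)^2$, it gives
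\[
 \|TF_j\|_2^2\le\sum_{J\colon(j,J)\text{ light}}\|\partial_JTF_j\|_2^2+\sum_{J\colon(j,J)\text{ heavy}}\;\sum_{J\subseteq S\subseteq H_j(J)}\hat F_j(S)^2 .
\]
Sum over $j\in\mathcal I$, and apply \Cref{lem:heavy}, \Cref{lem:light} and~\eqref{eq:total}:
\[
 \sum_{j\in\mathcal I}\|TF_j\|_2^2\le\frac12\sum_{j\in\mathcal I}\|TF_j\|_2^2+\frac12|\mathcal I|\tau^4+K^{O(m)}\tau .
\]
Since $|\mathcal I|\tau^4\le K\tau$, rearranging proves the lemma.
\end{proof}

\subsection{The middle slice} \label{sec:slice}

To pass from the slice to the cube, we set aside a few coordinates which absorb the constraint on the sum.

\begin{proof}[Proof of \Cref{thm:slice}]
Let $f$ be a bounded degree~$d$ function on the middle slice. We may assume that $n$ exceeds a large constant power of $2d/\epsilon$, since otherwise the tree can query every variable. Let $b=\lceil\epsilon n/32d\rceil$ and $\gamma=b/n$, so that $\epsilon/32d\le\gamma\le\epsilon/16d$.

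Choose a uniformly random set $B$ of $b$ coordinates, let $A$ be its complement, and let $g=\E[f\mid x|_A]$. If $x'$ is obtained from $x$ by randomly permuting the coordinates in $B$, then
\[
 \E_B\bigl[\|f-g\|_2^2\bigr]=\tfrac12\E[(f(x)-f(x'))^2].
\]
Condition on $x$ and $x'$ differing in $2t$ coordinates, where $2t\le b$. By symmetry, $(x,x')$ can then be sampled as follows. Choose a random perfect matching of $[n]$, choose $x$ uniformly from the $n/2$-dimensional cube on which matched coordinates are opposite, and negate $t$ random matched pairs. On this cube $f$ is bounded and has degree~$d$, and each of its monomials meets the $t$ pairs with probability at most $2dt/n\le d\gamma$. Thus $\E[(f(x)-f(x'))^2]\le4d\gamma$. We can therefore fix $B$ so that $\|f-g\|_2^2\le\epsilon/8$.

\smallskip

Let $\sigma=\frac1n\sum_{i\in A}x_i$. The conditional expectation of a degree~$r$ monomial in the variables of $B$ is a degree~$r$ polynomial in $\sigma$. Hence $g$ extends to a degree~$d$ function on $\{\pm1\}^A$, with $|g|\le1$ whenever $|\sigma|\le\gamma$. Let $M$ be the maximum of $|g|$ on $\{\pm1\}^A$. For $x\in\{\pm1\}^A$ and $|t|\le\gamma/2$, Hoeffding's inequality for $\mu_{tx}$ gives $|g(tx)|\le1+2e^{-\gamma^2n/8}M$. By Chebyshev's bound on the growth of a polynomial outside an interval,
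\[
 M\le(4/\gamma)^d\bigl(1+2e^{-\gamma^2n/8}M\bigr),
\]
and so $M\le2(4/\gamma)^d$, as $n$ is large.

Let $r=\lceil\gamma^{-2}\ln(2(4/\gamma)^d)\rceil$ and $F=(1-\sigma^2)^rg$. Then $F$ is bounded on all of $\{\pm1\}^A$, and its degree is $d+2r\le(2d/\epsilon)^{O(1)}$. On the slice, $(F-g)^2\le r\sigma^2$ and $\E[\sigma^2]\le1/n$, so $\|F-g\|_2^2\le r/n\le\epsilon/16$.

Finally, the density of $x|_A$ on the slice, relative to the uniform measure on $\{\pm1\}^A$, is at most
\[
 2^{n-b}\binom{b}{\lfloor b/2\rfloor}\Big/\binom{n}{n/2}\le\sqrt{2/\gamma}.
\]
Apply \Cref{thm:tree} to $F$ with error $(\epsilon/16)\sqrt{\gamma/2}$. The resulting tree has depth $2^{O(\log^3(2d/\epsilon))}$, and is $\epsilon/16$-close to $F$ on the slice. By the triangle inequality, it is $\epsilon$-close to $f$.
\end{proof}

\section{Final remarks} \label{sec:remarks}

\paragraph{The polynomial bound} The Aaronson--Ambainis conjecture asks to remove the factor $\log^2(2d)$ from the exponent in \Cref{thm:main}. Replacing the loss $K^{O(m)}$ in \Cref{thm:halving} by $K^{O(1)}$ would remove one of the two logarithms. The other comes from the number of rounds, since we appeal to block sensitivity afresh in each round. Removing it seems to require charging all rounds to a single application of \Cref{lem:bs}.

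\paragraph{Other slices} Consider the slice of weight $k\le n/2$. If $k\le d$ then every function on it has degree~$d$, so for large $n$ no analog of \Cref{thm:slice} is possible. For functions with values in a finite set, the exact threshold on $k$ for the junta theorem was found in~\cite{Filmus}. We expect that bounded functions also have a threshold, polynomial in $d/\epsilon$, above which they are $\epsilon$-close to shallow decision trees.

\end{document}
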